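\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{quest}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notations}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\PH}{PH}
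\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title[Center foliations without dynamical coherence]{Partially hyperbolic diffeomorphisms with a center foliation that are not dynamically coherent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an invariant center foliation does not imply dynamical coherence. On a closed $7$-manifold there is an open set of topologically mixing partially hyperbolic diffeomorphisms which preserve a foliation tangent to $E^c$ and admit no foliation tangent to $E^s\oplus E^c$. In every higher dimension there are open sets of such counterexamples that are center fixing.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold. We write $\PH(M)$ for the set of \emph{partially hyperbolic} diffeomorphisms of $M$, with the $C^1$ topology. Thus $f\in\PH(M)$ if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles and an integer $\ell>0$ such that all unit vectors $v^s\in E^s$, $v^c\in E^c$, $v^u\in E^u$ based at a common point satisfy
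\[
\|Df^\ell v^s\|<\min\{\tfrac12,\|Df^\ell v^c\|\}\qquad\text{and}\qquad \|Df^\ell v^u\|>\max\{2,\|Df^\ell v^c\|\}.
\]
All our foliations are continuous, with $C^1$ leaves tangent to a continuous bundle. The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\W^s$ and $\W^u$ \cite{HPS}.

\begin{definition}
A \emph{center foliation} of $f\in\PH(M)$ is a foliation tangent to $E^c$. The map $f$ is \emph{dynamically coherent} if both $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to $f$-invariant foliations. It is \emph{center fixing} if it has a center foliation each of whose leaves is mapped onto itself.
\end{definition}

A dynamically coherent map has an invariant center foliation, obtained by intersecting the two given ones. The converse is a basic open problem in the integrability theory of these systems. It is recorded in \cite{Po2}; see \cite{BuW} and \cite{PSW} for discussions of the notions involved.

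\begin{quest}\label{quest}
Suppose $f\in\PH(M)$ has an invariant center foliation. Is $f$ dynamically coherent?
\end{quest}

The goal of this article is to show that the answer is negative, in a robust way.

\begin{thm}\label{thm1}
There exist a closed $7$-manifold $M$ and a nonempty open set $\mathcal U\subset\PH(M)$, with $\dim E^s=\dim E^c=3$ and $\dim E^u=1$, such that for every $f\in\mathcal U$:
\begin{enumerate}[(i)]
\item $f$ has an invariant center foliation, which is plaque expansive and has all its leaves dense;
\item no complete immersed hypersurface is tangent to $E^{cs}$;
\item $f$ is topologically mixing.
\end{enumerate}
In particular $E^{cs}$ is tangent to no foliation, invariant or not, and $f$ is not dynamically coherent.
\end{thm}

Question \ref{quest} is closely tied to the study of center fixing maps. Martinchich \cite{Mar2} proved that a dynamically coherent center fixing map with $\dim E^c=1$ and a dense center leaf is a discretized Anosov flow, and asked whether coherence and density can be omitted. His proof consists in bounding the distance $d_c(x,f(x))$ along the center leaves. For one-dimensional center such a bound in turn implies coherence \cite{Mar1}. This implication is lost in higher dimension:

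\begin{cor}\label{cor1}
For every $k\geq4$ there is a nonempty open set of partially hyperbolic diffeomorphisms of a closed $(k+4)$-manifold, with $\dim E^c=k$, which are center fixing, have all center leaves dense, satisfy $\sup_x d_c(x,f(x))<\infty$, and are not dynamically coherent.
\end{cor}

Question \ref{quest} is known to have a positive answer under additional hypotheses, for instance when $E^c$ is uniquely integrable (see \cite{HPS,BuW}) or when the center foliation is uniformly compact \cite{BB}. Incoherent systems have been obtained in two ways: from a failure of the Frobenius condition inside $E^c$ \cite{Wi,Ha}, and from one-dimensional center bundles whose integral curves form cusps or merge \cite{HHU,BGHP}. In both cases the obstruction is found in the center bundle itself. In Theorem \ref{thm1}, on the contrary, the center foliation exists and is structurally stable.

Let us describe the construction. The manifold is Tomter's torus bundle over a compact quotient of $\SL_2(\R)$ \cite{To}. It carries a vector field $X$ to which no codimension one foliation is transverse, and an algebraic map $f_0$ preserving a smooth three-dimensional foliation $\cF$. We would like $\cF$ to be the center foliation and $X$ the unstable direction. This is false for $f_0$, because a direction $Z$ tangent to $\cF$ is expanded more than $X$. However, $Z$ is the bracket of $X$ with a weakly expanded direction. The main step uses the resulting contact structure to build a diffeomorphism $r$ such that $f_0\circ r$ reverses the order of the two rates at every point. The foliation $\cF$ survives this modification, although it is no longer smooth.

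Several tools come from earlier work. Partial hyperbolicity is obtained by composing a fixed map with a strongly hyperbolic one, as in \cite{BC,BGHP}. The center foliation comes from a semiconjugacy in the manner of Franks \cite{Fr} and from backward iterates of a transverse foliation, as in \cite{Po1}. The passage to robust mixing follows Pujals and Sambarino \cite{PS}.

Sections \ref{secmodel} to \ref{secmix} contain the proof of Theorem \ref{thm1}. Corollary \ref{cor1} is deduced in Section \ref{secfix}, which ends with some questions.

\section{The algebraic model}\label{secmodel}

In this section we introduce the manifold, the map $f_0$ and the coordinates used in the rest of the text.

Let $G=\SL_2(\R)$ and let $\hM=G\times\R^2\times\R^2$ be the Lie group with product
\[
(g,p,q)(g',p',q')=(gg',\,p+gp',\,q+gq').
\]
We regard $(p,q)$ as the $2\times2$ matrix with columns $p$ and $q$. With a bar denoting Galois conjugation, set
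\[
\cO=\left\{\begin{pmatrix}a&b\\3\bar b&\bar a\end{pmatrix}: a,b\in\Z[\sqrt2]\right\},\qquad \Gamma=\cO\cap G.
\]
The ring $\cO$ is a lattice in the space of real $2\times2$ matrices. Since $3$ is not a norm from $\Q(\sqrt2)$, the quaternion algebra $\Q\cO$ is a division algebra, and hence $\Gamma$ is a cocompact lattice in $G$ \cite[Chapter 5]{Ka}. So $\hG=\Gamma\ltimes\cO$ is a cocompact lattice in $\hM$, and
\[
M=\hG\backslash\hM
\]
is a closed $7$-manifold which fibers over $\Gamma\backslash G$ with fiber $\mathbb T^4$.

Let $e_1,e_2$ be the standard basis of $\R^2$. We use the following left-invariant vector fields. The fields $X$ and $Z$ move $p$ with velocities $ge_1$ and $ge_2$. The fields $Q_1$ and $Q_2$ move $q$ with the same velocities. The fields $Y,H,S$ move $g$, and correspond to the elements
\[
\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad \begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad\begin{pmatrix}0&1\\0&0\end{pmatrix}
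\]
of the Lie algebra of $G$. We declare these seven fields orthonormal, and denote their flows by $X_s,Y_s,H_s$ and so on.

Let $k_\sigma$ be the rotation of angle $\sigma\in\R/2\pi\Z$. The formulas
\[
g=k_\sigma\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad p=k_\sigma\begin{pmatrix}x\\z\end{pmatrix}
\]
define global coordinates $(x,y,z,t,\sigma,q)$ on $\hM$, in which
\[
X=e^{t/2}(\partial_x+y\partial_z),\qquad Z=e^{-t/2}\partial_z,\qquad Y=e^{-t}\partial_y,\qquad H=\partial_t .
\]
We will work with four left-invariant foliations, all of which descend to $M$:
\[
\begin{array}{c|c|c}
\text{foliation}&\text{spanned by}&\text{leaves in $\hM$ are the level sets of}\\ \hline
\cG&X,Z,Y,H&(\sigma,q)\\
\cF&Z,Y,H&(\sigma,q,x)\\
\cH&X,Z,Y&(\sigma,q,t)\\
\text{flat planes}&X,Z&(\sigma,q,t,y)
\end{array}
\]
On $T\cG$, the coframe dual to $(X,Z,Y,H)$ is
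\begin{equation}\label{coframe}
e^{-t/2}dx,\qquad e^{t/2}(dz-y\,dx),\qquad e^{t}dy,\qquad dt.
\end{equation}
The left-invariant forms $e^{-t}d\sigma=\det(ge_2,d(ge_2))$ and $g^{-1}dq$ give an orthonormal coframe of $TM/T\cG$.

Let $\lambda$ be a positive power of $3+2\sqrt2$. Right multiplication by $\diag(\lambda,\lambda^{-1})$ preserves $\cO$, so $L_\lambda(g,p,q)=(g,\lambda p,\lambda^{-1}q)$ is an automorphism of $\hM$ preserving $\hG$. Given $\mu\geq4$ with $\lambda\geq\mu^2$, the \emph{model map} is
\[
f_0=L_\lambda\circ H_{\log\mu},\qquad f_0(x,y,z,t,\sigma,q)=(\lambda x,\,y,\,\lambda z,\,t+\log\mu,\,\sigma,\,\lambda^{-1}q).
\]
It preserves the four foliations, and multiplies $X,Z,Y,H$ by $\lambda\mu^{-1/2}$, $\lambda\mu^{1/2}$, $\mu$, $1$ respectively. In particular it expands the leaves of $\cH$ by a factor at least $\mu$.

\begin{notation}
We write $T\cG=F\oplus B$, where $F$ is spanned by $X,Z$ and $B$ by $Y,H$. Matrices always refer to these ordered frames. For a foliation $\W$ we denote by $d_\W$ the leafwise distance and by $\W_R(m)$ the leafwise ball. A map of $M$ and its natural lift to $\hM$ are denoted by the same letter.
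\end{notation}

\begin{lemma}\label{lemmaminimal}
All leaves of $\cF$ and of $\cH$ are dense in $M$.
\end{lemma}

\begin{proof}
The trace form is rational and nondegenerate on $\Q\cO$. So a nonzero linear form with integer values on $\cO$ can be written $A\mapsto\tr(A_0A)$ with $A_0\in\Q\cO\setminus\{0\}$. As $A_0$ is invertible, this form vanishes on $(ge_2,0)$ for only one direction of $ge_2$. There are countably many such forms, so the linear flow $Z_s$ is minimal on some torus fiber.

Consider a nonempty closed set invariant under the flows of $Y$ and $Z$. The horocycle flow $Y_s$ is minimal on $\Gamma\backslash G$ \cite{He}, so the set meets every fiber. It therefore contains one whole fiber, hence the fibers over a dense horocycle, hence all of $M$.
\end{proof}

\section{Squeezing the direction $Z$}\label{secsqueeze}

The goal of this section is to construct, for every $K\geq2$, a diffeomorphism $r$ that weakens $Z$ relative to $X$ by a factor of order $K$ at every point. It will be a composition $r=r_2\circ r_1$. The map $r_1$ stretches the orbits of $X$ by $K$, except where they are sent into certain thin regions. The map $r_2$ compresses those regions by $K$ in the direction $Z$. We begin by choosing the regions.

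\begin{definition}
Write $\omega=(t,\sigma,q)$. Given numbers $x_0,y_0,z_0$, put
\[
w=z-z_0-y_0(x-x_0),\qquad v=y-y_0,
\]
so that $dz-y\,dx=dw-v\,dx$. A \emph{box} is a set
\[
\{|x-x_0|\leq\alpha,\ |w|\leq\beta,\ |v|\leq3\epsilon,\ |\omega-\omega_0|\leq\epsilon\}\subset\hM
\]
which projects injectively to $M$; we identify it with its projection. Its \emph{gate} is the part of $\{w=0\}$ where
\begin{equation}\label{inner}
|x-x_0|<\alpha/2,\qquad|v|<2\epsilon,\qquad|\omega-\omega_0|<\epsilon/2.
\end{equation}
\end{definition}

\begin{lemma}\label{lemmaboxes}
There are finitely many pairwise disjoint boxes in $M$ such that every orbit of $X$ meets one of their gates.
\end{lemma}

\begin{proof}
Call \emph{section} a set of the form
\[
\{x=x_0,\ |y-y_1|\leq5\epsilon,\ |z-z_1|\leq\epsilon,\ |\omega-\omega_0|\leq\epsilon\}
\]
which projects injectively to $M$. Its \emph{core} is the part where the three absolute values are less than $\epsilon/2$. Sections are transverse to $X$.

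We first find finitely many disjoint sections whose cores meet every orbit. Choose compact sets $C_1,\dots,C_n\subset\hM$ such that every orbit in $M$ meets the projection of one of them, and such that each $C_i$ has an open neighborhood $N_i$ projecting injectively. Suppose the orbits through $C_1,\dots,C_{i-1}$ have been dealt with. A compact orbit segment meets the sections chosen so far in a finite set. So for each $m\in C_i$ there is a section in $N_i$, centered on the orbit of $m$, which is disjoint from them in $M$. Its core meets the orbits of all points in a compact neighborhood of $m$. These properties persist under a small change of $x_0$. Finitely many such neighborhoods cover $C_i$, and we make the corresponding sections disjoint by giving them distinct values of $x_0$.

For small $\alpha$ the sections remain disjoint and embedded when thickened to $|x-x_0|\leq\alpha$. Given one of them, consider the boxes with
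\[
y_0=y_1-\tfrac32\epsilon,\qquad\beta=\tfrac18\alpha\epsilon,\qquad z_0\in z_1+\tfrac12\alpha\epsilon\Z,\qquad|z_0-z_1|\leq\tfrac34\epsilon.
\]
They are pairwise disjoint, and lie in the thickened section if $\alpha$ is small. A point of the core has $\epsilon<v<2\epsilon$, and has $|w|\leq\alpha\epsilon/4$ for one of these values of $z_0$. Along its orbit $v$ and $\omega$ are constant and $dw/dx=v$. So the orbit reaches $w=0$ with $|x-x_0|\leq\alpha/4$.
\end{proof}

We fix these boxes from now on. In each of them choose a smooth function $\chi(x,v,\omega)$ with values in $[0,1]$ which equals $1$ on the set \eqref{inner}, vanishes near the boundary of the range of $(x,v,\omega)$, and satisfies
\[
v\chi_v\leq0\ \text{ everywhere},\qquad\chi_v=0\ \text{ for }|v|\leq2\epsilon.
\]
A product of bump functions will do. Then fix $\theta>0$ so small that, in every box,
\begin{equation}\label{theta}
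\theta\leq\frac\beta{16},\qquad2\theta|\chi_x|\leq\epsilon,\qquad2\theta|\chi_{xv}|\leq\frac14,\qquad\frac{64\epsilon\theta}{\beta}|\chi_v|\leq\frac14 .
\end{equation}
Let $U$ be the union over all boxes of the sets given by \eqref{inner} and $|w|<\theta$. Let $U'$ be the union of the sets given by \eqref{inner} and $\beta/2<w<\beta$. The open set $U$ meets every orbit of $X$. Moving from a gate along $Z$, one sees that the open set $U'$ meets every flat plane. None of these objects depends on $K$.

\begin{lemma}\label{lemmacobound}
There are smooth functions $\psi,\tau:M\to\R$ such that $\psi\geq0$, $\psi$ vanishes outside $U$, and $1+X\tau=\psi$.
\end{lemma}

\begin{proof}
By compactness there are $T>0$ and a smooth $\psi_0\geq0$ supported in $U$ such that $I=\int_0^T\psi_0\circ X_s\,ds$ is positive everywhere. Put $\phi_s=(\psi_0\circ X_s)/I$, so that $\int_0^T\phi_s\,ds=1$, and define
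\[
\psi=\int_0^T\phi_s\circ X_{-s}\,ds,\qquad\tau=-\int_0^T\!\!\int_0^s\phi_s\circ X_{-u}\,du\,ds.
\]
Each $\phi_s\circ X_{-s}$ is nonnegative and supported in $U$, and $X\tau=\int_0^T(\phi_s\circ X_{-s}-\phi_s)\,ds=\psi-1$.
\end{proof}

We define $r_1$ through its inverse:
\[
r_1^{-1}(m)=X_{(1-1/K)\tau(m)}(m).
\]
Along each orbit of $X$ this map has bounded displacement and positive derivative
\[
\psi_K=\frac1K+\Big(1-\frac1K\Big)\psi ,
\]
so it is a diffeomorphism. It preserves every flat plane. Since $X$ and $Z$ commute, the derivative of $r_1$ on $T\cG=F\oplus B$ has the form
\begin{equation}\label{Dr1}
\begin{pmatrix}\ba_1&*\\0&\mathrm{Id}\end{pmatrix},\qquad\ba_1=\begin{pmatrix}1/(\psi_K\circ r_1)&*\\0&1\end{pmatrix}.
\end{equation}

The map $r_2$ is the identity outside the boxes. For each box choose a smooth function $\varphi:\R\to\R$, supported in $(-\beta/2,\beta/2)$, with
\[
\varphi(s)=(K-1)s\ \text{ for }|s|\leq\theta/K,\qquad|\varphi|\leq2\theta,\qquad-8\theta/\beta\leq\varphi'\leq K-1.
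\]
In the box set $r_2(x,w,v,\omega)=(x,\bar w,\bar v,\omega)$, where $\bar w$ and $\bar v$ are determined by
\begin{equation}\label{r2}
w=\bar w+\chi\,\varphi(\bar w),\qquad\bar v=V\cdot\big(v-\chi_x\,\varphi(\bar w)\big),\qquad V=\frac1{1+\chi\,\varphi'(\bar w)} .
\end{equation}
Here $\chi$ and its derivatives are evaluated at $(x,v,\omega)$. Let $J$ be the partial derivative $\partial\bar v/\partial v$ taken with $x,\bar w,\omega$ fixed. We view $V$ and $J$ as functions of the source point of $r_2$, equal to $1$ outside the boxes.

\begin{lemma}\label{lemmar2}
The map $r_2$ is a smooth diffeomorphism, equal to the identity on $U'$. One has $1/K\leq V\leq2$ and $J\geq V/2$ everywhere, and $V=1/K$ on $U$.
\end{lemma}

\begin{proof}
The bounds on $\varphi'$ give $1/2\leq1+\chi\varphi'\leq K$. So $1/K\leq V\leq2$, and $(x,w,v,\omega)\mapsto(x,\bar w,v,\omega)$ is a diffeomorphism of the box which is the identity near the boundary. On $U$ we have $\chi=1$ and $\bar w=w/K$, hence $V=1/K$. Differentiating \eqref{r2} gives
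\[
J=V\Big[\,1-\chi_{xv}\varphi-V(v-\chi_x\varphi)\chi_v\varphi'\,\Big].
\]
By \eqref{theta}, $|\chi_{xv}\varphi|\leq1/4$ and $|\chi_x\varphi|\leq\epsilon$. Where $\chi_v\neq0$ we have $|v|>2\epsilon$, so $(v-\chi_x\varphi)\chi_v\leq0$. The last term in the bracket, with its sign, is therefore nonnegative if $\varphi'\geq0$. If $\varphi'<0$, its absolute value is at most $2\cdot4\epsilon\cdot|\chi_v|\cdot8\theta/\beta\leq1/4$. Thus $J\geq V/2>0$.

It follows that $(x,\bar w,v,\omega)\mapsto(x,\bar w,\bar v,\omega)$, which is the identity near the boundary, is also a diffeomorphism of the box. The map $r_2$ is the composition of these two diffeomorphisms, and both are the identity for $|w|>\beta/2$.
\end{proof}

The next proposition collects the properties of $r=r_2\circ r_1$. Its lift to $\hM$ is the one defined by the same formulas, which commutes with $\hG$.

\begin{prop}\label{propr}
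There is a constant $C_0$, independent of $K$, with the following properties.
\begin{enumerate}[(i)]
\item In $\hM$ the map $r$ preserves each leaf of $\cH$, and $d_{\cH}(m,r(m))\leq C_0$ for every $m$.
\item Write $Dr|_{T\cG}=\left(\begin{smallmatrix}\ba&\bb\\\bc&\bd\end{smallmatrix}\right)$ with respect to $F\oplus B$. Then $\ba$ is upper triangular, and its diagonal entries satisfy $0<a_{22}\leq C_0\,a_{11}/K$.
\item The matrix $\Delta=\bd-\bc\ba^{-1}\bb$ is upper triangular, with $\Delta_{11}\geq1/(2K)$ and $\Delta_{22}=1$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $r_1$ moves points by at most $\max|\tau|$ along $X$, and $r_2$ moves points within the $\cH$-plaques of the boxes. This gives (i).

On vectors of $F$ we have $dv=0$ and $d\omega=0$. So \eqref{r2} gives $d\bar w=V(dw-\chi_x\varphi\,dx)$, and therefore
\[
d\bar w-\bar v\,dx=V\,(dw-v\,dx)\qquad\text{on }F.
\]
By \eqref{coframe}, the upper left block of $Dr_2$ is $\diag(1,V)$. Together with \eqref{Dr1} this shows that $\ba$ is upper triangular with positive diagonal, and that
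\[
a_{22}/a_{11}=(V\psi_K)\circ r_1 .
\]
On $U$ we have $V=1/K$ and $\psi_K\leq1+\max\psi$. Outside $U$ we have $V\leq2$ and $\psi_K=1/K$. This proves (ii).

The matrix $\Delta$ is characterized as follows: if $\zeta\in T\cG$ and $Dr(\zeta)\in B$, then $\Delta$ sends the $B$-component of $\zeta$ to $Dr(\zeta)$. Since $Dr_1$ does not change $B$-components, we may compute with $r_2$ alone. The image of a vector lies in $B$ exactly when $dx=d\bar w=0$ on it. In that case $d\bar v=J\,dv+(*)\,dt$, while $t$ is unchanged. So $\Delta$ is upper triangular with diagonal $(J\circ r_1,1)$, and (iii) follows from Lemma \ref{lemmar2}.
\end{proof}

\section{The map $f$ is partially hyperbolic}\label{secPH}

In this section we fix the constants and prove that
\[
f=f_0\circ r
\]
is partially hyperbolic.

Let $U'_\delta$ be the open set of points whose closed $\delta$-ball lies in $U'$. By compactness we can fix $\delta>0$ such that $U'_\delta$ still meets every flat plane. Put $\mu=K^{3/4}$, and fix $K$ so large that
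\begin{equation}\label{K}
\mu\geq4,\qquad\frac{C_0\,\mu}{K}\leq\frac12,\qquad\frac{\mu}{2K}\geq\frac4\mu,\qquad\frac{4C_0}{\mu}<\delta .
\end{equation}
The last inequality is only used in Section \ref{secmix}. The map $r$ is now fixed. The number $\lambda$ is chosen last, and all statements from here on are made for $\lambda$ large enough.

\begin{prop}\label{propPH}
The map $f$ has a dominated splitting
\[
TM=E^s\oplus E^0\oplus E^{wu}\oplus E^u
\]
with dimensions $3,2,1,1$, where $E^s$ is uniformly contracted and $E^+=E^{wu}\oplus E^u$ is uniformly expanded. Thus $f$ is partially hyperbolic with $E^c=E^0\oplus E^{wu}$. Moreover:
\begin{enumerate}[(i)]
\item $E^{cu}=T\cG$ and $E^+\subset T\cH$;
\item $E^u$ is spanned by a unit vector field whose $X$-component is at least $1/2$, and $Df$ preserves the corresponding orientation;
\item $X$ is everywhere transverse to $E^{cs}$.
\end{enumerate}
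\end{prop}

\begin{proof}
Write $f=L_\lambda\circ h$, where $h=H_{\log\mu}\circ r$ does not depend on $\lambda$. In this proof $\ba,\bb,\bc,\bd,\Delta$ denote the matrices associated with $h$ instead of $r$. By Proposition \ref{propr} and \eqref{K}, the matrix $\ba$ is upper triangular with $0<a_{22}\leq a_{11}/2$, and $\Delta$ is upper triangular with diagonal entries at least $4/\mu$. We have
\[
Df|_{T\cG}=\begin{pmatrix}\lambda\ba&\lambda\bb\\\bc&\bd\end{pmatrix}.
\]

The graphs of continuous bundle maps $\ell:F\to B$ and $\ell':B\to F$ are invariant if
\[
\ell\circ f=\lambda^{-1}(\bc+\bd\ell)(\ba+\bb\ell)^{-1},\qquad
\ell'=-\ba^{-1}\bb+\lambda^{-1}\ba^{-1}(\ell'\circ f)(\bc\ell'+\bd).
\]
For large $\lambda$ these are fixed point equations for contractions of small balls, in the uniform norm, around $0$ and around $-\ba^{-1}\bb$. Their solutions satisfy $\ell=O(1/\lambda)$ and $\ell'=-\ba^{-1}\bb+O(1/\lambda)$. Call the two graphs $E^+$ and $E^0$. Then $T\cG=E^0\oplus E^+$, with angle bounded below independently of $\lambda$. Identifying $E^+$ with $F$ and $E^0$ with $B$ by projection,
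\begin{equation}\label{blocks}
Df|_{E^+}=\lambda\big(\ba+O(1/\lambda)\big),\qquad Df|_{E^0}=\bd+\bc\ell'=\Delta+O(1/\lambda).
\end{equation}
So $E^+$ is uniformly expanded and dominates $E^0$.

The matrix $\ba$ sends the direction of $X+sZ$ to that of $X+s'Z$, where $s'=a_{22}s/(a_{11}+a_{12}s)$. For some small $\kappa<1/10$, independent of $\lambda$, it therefore maps the cone $|s|\leq\kappa$ strictly into itself and preserves each of its two halves. By \eqref{blocks} so does $Df|_{E^+}$. The cone criterion gives a dominated splitting $E^+=E^{wu}\oplus E^u$, with $E^u$ inside the cone and $E^{wu}$ outside. This proves (ii). The projection of $X$ to $E^+$ along $E^0$ is $X+O(1/\lambda)$ and lies in the cone. Hence $X\notin E^0\oplus E^{wu}$.

It remains to find $E^s$. Rescaling one vector of the frame of $B$ by a constant makes the off-diagonal entry of $\Delta$ as small as we wish. So by \eqref{blocks} there is $c>0$ with
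\[
\|Df^n\zeta\|\geq c\,(2/\mu)^n\|\zeta\|\qquad\text{for all }\zeta\in T\cG,\ n\geq0.
\]
On the other hand $f$ acts on $(t,\sigma,q)$ exactly as $f_0$ does, so
\[
f^*(e^{-t}d\sigma)=\mu^{-1}e^{-t}d\sigma,\qquad f^*(g^{-1}dq)=\lambda^{-1}\big[(g\circ h)^{-1}g\big]\,g^{-1}dq.
\]
The matrix in square brackets is $\hG$-invariant, hence bounded, and does not depend on $\lambda$. Thus $Df$ has norm $1/\mu$ on $TM/T\cG$. An invariant subbundle that dominates the quotient has a continuous invariant complement, given by the usual geometric series. This complement $E^s$ satisfies $\|Df^n|_{E^s}\|=O(\mu^{-n})$, so it is contracted and is dominated by $T\cG$.

Since $X\in T\cG$ and $E^{cs}\cap T\cG=E^0\oplus E^{wu}$, we get (iii). Finally, $dt|_{T\cG}$ is bounded and $f$-invariant. It must vanish on the expanded bundle $E^+$, which completes (i).
\end{proof}

\section{Existence of the center foliation}\label{seccenter}

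The goal of this section is to show that item (i) of Theorem \ref{thm1} holds in a neighborhood of $f$. We work in $\hM$, and start by comparing $f$ with the model.

\begin{lemma}\label{lemmaPhi}
The maps $f_0^{-n}\circ f^n$ converge uniformly to a continuous map $\Phi:\hM\to\hM$. It commutes with $\hG$, preserves each leaf of $\cH$, and satisfies
\[
\Phi\circ f=f_0\circ\Phi,\qquad d_{\cH}(\Phi(m),m)\leq2C_0,\qquad d_{\cH}(\Phi(m),r(m))\leq2C_0/\mu .
\]
\end{lemma}

\begin{proof}
Each $\Phi_n=f_0^{-n}\circ f^n$ commutes with $\hG$ and preserves each leaf of $\cH$. We have $\Phi_0=\mathrm{id}$, $\Phi_1=r$ and $\Phi_{n+1}=f_0^{-n}\circ r\circ f^n$. Since $f_0^{-1}$ contracts $\cH$ by $1/\mu$, Proposition \ref{propr}(i) gives $d_{\cH}(\Phi_{n+1}(m),\Phi_n(m))\leq C_0\mu^{-n}$. The lemma follows by summation.
\end{proof}

Let $\xi=x\circ\Phi$. Then $\xi\circ f=\lambda\xi$, and $|\xi-x|\leq2C_0e^{t/2}$ by \eqref{coframe}.

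\begin{lemma}\label{lemmamonotone}
The function $\xi$ maps each oriented leaf of $\W^u$ onto $\R$ by an increasing homeomorphism.
\end{lemma}

\begin{proof}
Consider a positively oriented unstable segment of length $l$ from $m$ to $m'$. By Proposition \ref{propPH}, $t$ is constant on it and $x(m')-x(m)\geq e^{t/2}l/2$. Hence
\[
\xi(m')-\xi(m)\geq e^{t/2}(l/2-4C_0).
\]
This shows that $\xi$ is onto, and that $\xi(m')>\xi(m)$ when $l>8C_0$. Every segment has a forward iterate of such a length, and $\xi\circ f=\lambda\xi$. So $\xi(m')>\xi(m)$ for every $l>0$.
\end{proof}

\begin{prop}\label{propcenter}
The level sets of $(\sigma,q,\xi)$ are the leaves of a foliation tangent to $E^c$. It descends to an $f$-invariant center foliation $\W^c$ of $M$, all of whose leaves are dense.
\end{prop}

\begin{proof}
Let $\xi_n=x\circ f_0^{-n}\circ f^n=\lambda^{-n}x\circ f^n$. The level sets of $(\sigma,q,\xi_n)$ are the leaves of the smooth foliation $f^{-n}(\cF)$. By Proposition \ref{propPH}(ii), $T\cF$ is a complement of $E^u$ in $T\cG=E^c\oplus E^u$. By domination, the tangent bundles of $f^{-n}(\cF)$ converge uniformly to $E^c$.

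Fix $m\in\hM$. Complete $(\sigma,q)$ to a smooth chart at $m$ by coordinates in $\R^3\times\R$, so that the factor $\R^3$ is tangent to $E^c(m)$ and the factor $\R$ to $E^u(m)$. There is a disc in $\R^3$ with the following property: for all $m'$ near $m$ and all large $n$, the leaf of $f^{-n}(\cF)$ through $m'$ contains a graph of small slope over this disc which passes through $m'$. By the Arzel\`a--Ascoli theorem and the convergence of the tangent bundles, a subsequence converges to a $C^1$ graph tangent to $E^c$. As $\xi_n\to\xi$ locally uniformly, $\xi$ is constant on this graph.

Every point of $\cG(m')$ close to $m$ is joined to the graph by a short unstable segment. By Lemma \ref{lemmamonotone}, near $m$ the graph is therefore the whole level set of $(\sigma,q,\xi)$ through $m'$. In particular these graphs are locally unique, and any two are locally equal or disjoint. By uniqueness and compactness they depend continuously on $m'$. So they are the plaques of a foliation, with $(\sigma,q,\xi)$ as transverse coordinates.

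By Lemma \ref{lemmamonotone}, sliding along unstable leaves retracts a leaf of $\cG$ onto any level set of $\xi$ in it. So the level sets are connected, and the leaves of our foliation are exactly the $\Phi$-preimages of the leaves of $\cF$. This shows that it is invariant under $\hG$ and under $f$.

Finally, $(\sigma,q,\xi)$ is an open map. So the $\W^c$-saturation of a nonempty open set is the $\Phi$-preimage of a nonempty open $\cF$-saturated set. By Lemma \ref{lemmaminimal} its $\hG$-translates cover $\hM$. Hence every leaf of $\W^c$ is dense in $M$.
\end{proof}

Let $\W$ be an $f$-invariant foliation. An \emph{$\epsilon$-pseudo-orbit along $\W$} is a sequence $(m_n)_{n\in\Z}$ with $m_{n+1}\in\W_\epsilon(f(m_n))$ for all $n$. The foliation is \emph{plaque expansive} if, for small $\epsilon$, any two such sequences with $d(m_n,m'_n)<\epsilon$ for all $n$ have $m_0$ and $m_0'$ in a common plaque. We will use the following stability theorem; see also \cite[Sections 2 and 5]{PSW}.

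\begin{thm}[{\cite[Theorems 7.1 and 7.2]{HPS}}]\label{thmHPS}
Let $f$ be a diffeomorphism of a closed manifold which is normally hyperbolic at an invariant foliation $\W$. Suppose that $\W$ is plaque expansive, which is always the case if $\W$ is $C^1$. Then every $f'$ that is $C^1$-close to $f$ has a plaque expansive invariant foliation $\W'$ tangent to the continuation of $T\W$. There is a homeomorphism $\mathfrak h$, close to the identity and sending $\W$ to $\W'$, such that $f'(\mathfrak h(m))$ and $\mathfrak h(f(m))$ lie in a common plaque for every $m$.
\end{thm}

\begin{prop}\label{propPE}
The foliation $\W^c$ is plaque expansive.
\end{prop}

\begin{proof}
Take two $\epsilon$-pseudo-orbits along $\W^c$ which stay $\epsilon$-close. Lift them to $\hM$ so that they remain close pseudo-orbits, and apply $\Phi$. We obtain pseudo-orbits $(m_n)$ and $(m_n')$ of $f_0$ along $\cF$, whose jumps and mutual distances are small with $\epsilon$. We label their coordinates accordingly. As $(\sigma,q,x)$ is constant along $\cF$,
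\[
(\sigma_n,q_n,x_n)=(\sigma_0,\lambda^{-n}q_0,\lambda^nx_0).
\]
For small $\epsilon$ we also have $t_{n+1}-t_n\geq1$ and $\|g_n\|\leq\|g_0\|\mu^{|n|}$. The same holds for $(m_n')$.

The elements $m_n^{-1}m_n'$ are close to the identity, so $|p_n-p_n'|$ and $|q_n-q_n'|$ are $O(\mu^{|n|})$. Since $\lambda>\mu$, letting $n\to-\infty$ gives $q_0=q_0'$. Next,
\[
\det(g_ne_2,g_n'e_2)=e^{-(t_n+t_n')/2}\sin(\sigma_0'-\sigma_0)
\]
is bounded. Letting $n\to-\infty$ shows that $g_0e_2$ and $g_0'e_2$ are parallel. As $g_0^{-1}g_0'$ is close to the identity, $\sigma_0=\sigma_0'$. Then $\lambda^n|x_0-x_0'|\leq|p_n-p_n'|$, and letting $n\to+\infty$ gives $x_0=x_0'$.

So the initial points of the original pseudo-orbits are close and have the same transverse coordinates $(\sigma,q,\xi)$. They lie in a common plaque.
\end{proof}

By Theorem \ref{thmHPS}, item (i) of Theorem \ref{thm1} holds for all diffeomorphisms close to $f$.

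\section{No center-stable foliation}\label{secnocs}

The goal of this section is to prove item (ii) of Theorem \ref{thm1}. The obstruction depends only on the vector field $X$, whose flow contains copies of the geodesic flow of the Euclidean plane. Hypersurfaces are $C^1$, nonempty and without boundary, and completeness refers to the induced metric.

\begin{prop}\label{propnocs}
Let $E\subset TM$ be a continuous hyperplane field transverse to $X$. Then no complete immersed hypersurface is tangent to $E$.
\end{prop}

\begin{proof}
Suppose $\iota:\mathcal L\to M$ is such a hypersurface, and let $m_0\in\hM$ project into its image. Consider the immersion
\[
j:\R\times\R^2\to M,\qquad j(s,p)=\hG\,m_0\cdot(k_s,p,0).
\]
It pulls the metric back to $2ds^2+|dp|^2$, and it sends the vector $k_se_1$ of the factor $\R^2$ to $X$. So $j$ is transverse to $\iota$. Let $\Sigma$ be a connected component of
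\[
\{(l,s,p)\in\mathcal L\times\R\times\R^2:\ \iota(l)=j(s,p)\}.
\]
The projection to $\R\times\R^2$ makes $\Sigma$ a complete immersed $C^1$ surface. It is tangent to the kernel of a continuous $1$-form $\alpha$ with $\alpha(k_se_1)=1$. This form is pulled back from the compact manifold $M$, so $\|\alpha\|\leq C$ for some constant $C$.

The vector field $\partial_s-\alpha(\partial_s)k_se_1$ is bounded and tangent to $\Sigma$. Give $\Sigma$ a smooth structure compatible with its $C^1$ structure, and approximate this field by a smooth bounded field $\nu$ on $\Sigma$ with $ds(\nu)\geq1/2$. By completeness the flow of $\nu$ is defined for all time. Each of its orbits crosses each level $\Sigma_s$ of the function $s$ exactly once. It follows that every $\Sigma_s$ is connected, and that $\Sigma_0$ lies within bounded distance of $\Sigma_s$ for each fixed $s$.

Now view $\Sigma_s$ as a curve in $\R^2$. It is connected, complete, and tangent to $k_se_2-\alpha(k_se_2)\,k_se_1$. Hence it is the graph of a $C$-Lipschitz function from the whole line $\R k_se_2$ to the line $\R k_se_1$. In particular $\Sigma_0$ is unbounded. Choose points $p_n\in\Sigma_0$ tending to infinity such that $p_n/|p_n|$ converges, and choose $s$ so that the limit is $k_se_1$. Then the distance from $p_n$ to the Lipschitz graph $\Sigma_s$ tends to infinity, a contradiction.
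\end{proof}

By Proposition \ref{propPH}(iii) and the continuous dependence of the invariant bundles, $E^{cs}$ is transverse to $X$ for every diffeomorphism close to $f$. So item (ii) of Theorem \ref{thm1} holds in a neighborhood of $f$. The leaves of a foliation of a closed manifold are complete, so Question \ref{quest} is already answered at this point.

\section{Robust mixing}\label{secmix}

This section ends the proof of Theorem \ref{thm1}. We first show that the stable foliation of $f$ is minimal, and then make this property robust by a small perturbation. Let
\[
O=r_1^{-1}(U'_\delta),\qquad O_1=r_1^{-1}(U').
\]
These open sets do not depend on $\lambda$. We have $\overline O\subset O_1$, and $r=r_1$ on $O_1$. Since $r_1$ preserves each flat plane, $O$ meets all of them. Let $\W^+$ be the strong unstable foliation tangent to $E^+$.

\begin{lemma}\label{lemmastay}
Every nonempty open subset of a leaf of $\W^+$ contains a point whose forward orbit eventually stays in $O$. The same holds for all diffeomorphisms close to $f$.
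\end{lemma}

\begin{proof}
By compactness there are $R>\epsilon>0$, independent of $\lambda$, such that every flat disc of radius $R$ contains the center of a ball of $M$ of radius $3\epsilon$ included in $O$. As $\lambda\to\infty$ the bundle $E^+$ converges uniformly to the smooth bundle $F$, and its expansion rate tends to infinity. So for large $\lambda$ every $\W^+$-ball of radius $3R$ contains a closed $\W^+$-ball of radius $\epsilon$ which lies in $O$ and whose image contains a $\W^+$-ball of radius $3R$. This remains true for nearby diffeomorphisms.

Some iterate of the given open set contains a $\W^+$-ball of radius $3R$. The point is obtained from the resulting nested sequence of compact sets.
\end{proof}

\begin{lemma}\label{lemmafiber}
If the forward orbit of $m\in\hM$ eventually projects into $O$, then $\Phi^{-1}(\Phi(m))=\{m\}$.
\end{lemma}

\begin{proof}
After iterating, we may assume that the whole forward orbit projects into $O$. Suppose $\Phi(m')=\Phi(m)$. By Lemma \ref{lemmaPhi} and \eqref{K}, for every $n\geq0$,
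\[
d_{\cH}(f^n(m),f^n(m'))\leq4C_0,\qquad d_{\cH}\big(r(f^n(m)),r(f^n(m'))\big)\leq4C_0/\mu<\delta .
\]
The point $r(f^n(m))$ projects into $U'_\delta$, so $r(f^n(m'))$ projects into $U'$. Since $r_2$ is the identity on $U'$, both forward orbits are orbits of $f_0\circ r_1$.

This map preserves $y$ and increases $t$ by $\log\mu$. By \eqref{coframe} the quantity $e^t|y-y'|$ is at most $4C_0$ along the two orbits. Hence $y(m)=y(m')$, and the two points lie in the same flat plane. For large $\lambda$ the map $f_0\circ r_1$ uniformly expands flat planes. These are cosets of a closed subgroup, so two distinct points of a flat plane cannot remain at bounded distance in $\hM$. Thus $m=m'$.
\end{proof}

\begin{prop}\label{propsminimal}
Every leaf of $\W^s$ meets every nonempty open subset of a leaf of $\cG$ in $M$.
\end{prop}

\begin{proof}
Let $D$ be such a subset, lifted to $\hM$. By the last two lemmas it contains a point $m$ with $\Phi^{-1}(\Phi(m))=\{m\}$. The map $\Phi$ is proper and preserves each leaf of $\cG$. So $D\supset\Phi^{-1}(D')$ for some neighborhood $D'$ of $\Phi(m)$ in its leaf, and
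\[
f^n(D)\supset\Phi^{-1}(f_0^n(D')).
\]
The map $f_0$ commutes with $H_s$ and expands $\cH$. Hence $f_0^n(D')$ contains a set $\bigcup_{|s|\leq\epsilon}H_s(D_n)$, where $\epsilon>0$ is fixed and the $D_n$ are $\cH$-balls whose radii tend to infinity. Since $\Phi$ moves points a bounded distance along $\cH$, the same is true of $f^n(D)$.

By Lemma \ref{lemmaminimal}, the projection of $f^n(D)$ to $M$ then contains $\cG$-balls of a fixed radius whose centers become arbitrarily dense as $n$ grows. As $\W^s$ is transverse to $\cG$, for large $n$ this projection meets every stable leaf. By invariance of $\W^s$, so does the projection of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Items (i) and (ii) hold in a neighborhood of $f$. It remains to find an open set of mixing diffeomorphisms in that neighborhood.

For $\zeta=\zeta^0+\zeta^+\in E^0\oplus E^+$ define the norm
\[
\|\zeta\|'=\max\{\|\zeta^+\|,\ |e^tdy(\zeta^0)|,\ |dt(\zeta)|\},
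\]
recalling that $dt(\zeta^+)=0$. On $O_1$ we have $r=r_1$, so \eqref{Dr1} and \eqref{blocks} give $Df|_{E^0}=\diag(\mu,1)$ there. Hence $\|Df\zeta\|'\geq2\|\zeta\|'$ on $O_1$ whenever the maximum is attained by one of the first two terms.

Let $T:M\to\R$ be a smooth function which agrees with $t$ on each box. For small $\eta>0$ let
\[
f_\eta=f_0\circ h_\eta\circ r,\qquad h_\eta(m)=H_{\eta T(m)}(m).
\]
These diffeomorphisms preserve $\cG$ and converge to $f$ as $\eta\to0$. On $O_1$ they multiply $dt|_{T\cG}$ by $1+\eta$. So for small $\eta$,
\begin{equation}\label{expand}
\|Df_\eta\zeta\|'\geq(1+\eta)\|\zeta\|'\qquad\text{for all }\zeta\in T\cG\text{ based in }O_1.
\end{equation}

Since $\cG$ is smooth, Theorem \ref{thmHPS} shows that every $f'$ close to $f$ has an invariant foliation $\W^{cu}$ tangent to $E^{cu}$. It is subfoliated by the strong foliation $\W^+$ of $f'$. We measure its leaves with a fixed continuous extension of $\|\cdot\|'$ to $TM$. Fix $\rho>0$ such that, for all these maps, $\W^{cu}$-balls of radius $\rho$ centered in $O$ lie in $O_1$.

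By Proposition \ref{propsminimal} and compactness, there is $R$ such that every stable ball of radius $R$ of $f$ meets every $\cG$-ball of radius $\rho/2$. These intersections are transverse. So there is a neighborhood $\mathcal V$ of $f$ in which every stable leaf meets every $\W^{cu}$-ball of radius $\rho$. We take $\mathcal V$ small enough that items (i), (ii) and Lemma \ref{lemmastay} hold in it.

Fix $\eta$ such that $f_\eta\in\mathcal V$ and \eqref{expand} holds. Let $\mathcal U\subset\mathcal V$ be an open neighborhood of $f_\eta$ in which $E^{cu}$ is expanded by at least $1+\eta/2$ at all points of $O_1$.

Let $f'\in\mathcal U$ and let $D\subset M$ be open and nonempty. By Lemma \ref{lemmastay}, the forward orbit of some point of $D$ eventually stays in $O$. By the expansion on $O_1$, some iterate of $D$ contains a $\W^{cu}$-ball of radius $\rho$. Hence that iterate, and so $D$ itself, meets every stable leaf. Thus the stable foliation of $f'$ is minimal. The backward iterates of any nonempty open set contain larger and larger stable balls, and so they become arbitrarily dense. This shows that $f'$ is topologically mixing.
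\end{proof}

\section{Center fixing diffeomorphisms}\label{secfix}

In this section we obtain center fixing examples by suspension, and point out what the construction leaves open.

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $M_f$ be the mapping torus of $f$. On $M_f\times\mathbb T^{k-4}$, let $\tilde f$ be the product of the time one map of the suspension flow with the identity. It is partially hyperbolic, and its center bundle is the sum of $E^c$, the flow direction and the tangent bundle of $\mathbb T^{k-4}$. The suspension of $\W^c$, multiplied by $\mathbb T^{k-4}$, is a center foliation with all leaves dense. The map $\tilde f$ moves every point a bounded distance inside its own leaf.

This foliation is plaque expansive. Indeed, take two $\epsilon$-pseudo-orbits along it which stay $\epsilon$-close, and project them to $M_f$. For each turn around the base circle, slide one pair of corresponding points along the flow to the fiber $M$. We obtain two $C\epsilon$-pseudo-orbits of $f$ along $\W^c$ which stay $C\epsilon$-close, with $C$ independent of $\epsilon$, and Proposition \ref{propPE} applies. By Theorem \ref{thmHPS}, every diffeomorphism near $\tilde f$ is center fixing, has all center leaves dense, and has bounded center displacement.

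For such a diffeomorphism, $E^{cs}$ is a hyperplane field which is transverse to $X$ along every copy of $M$ given by a time in $[0,1]$ and a point of $\mathbb T^{k-4}$. A complete hypersurface tangent to it would cut one of these copies in a complete hypersurface of $M$, tangent to a continuous hyperplane field transverse to $X$. This contradicts Proposition \ref{propnocs}.
\end{proof}

\begin{remark}
The pointwise nature of partial hyperbolicity is essential in our construction. By the inequality in the proof of Lemma \ref{lemmamonotone}, the length of an unstable segment of $f$ grows at most like $(\lambda\mu^{-1/2})^n$. On the other hand $\Phi$ sends $\W^c$ to $\cF$, along which $f_0$ expands the direction $Z$ at the larger rate $\lambda\mu^{1/2}$.
\end{remark}

The three center directions play different roles: $Z$ is the direction being squeezed, $Y$ makes the squeezing possible, and the flow of $H$ provides the contraction of $S$. The method therefore says nothing about Question \ref{quest} when $\dim E^c\leq2$. We also do not know the answer for absolutely partially hyperbolic diffeomorphisms, or for volume preserving ones.

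\end{document}
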